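\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\WFA}{\mathrm{WF}_{\!A}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\singsupp}{sing\,supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ini}{in}

\title{Blind detector surfaces in photoacoustic tomography:\\
the Agranovsky--Quinto cone conjecture\\ for generic supports in every dimension}
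\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Agranovsky and Quinto conjectured that the points about which all
spherical means of a nonzero compactly supported function vanish form
a harmonic cone, up to a set of codimension two. We prove this in
every dimension for all distributions whose support touches its
circumscribed sphere nondegenerately. The condition is open and dense
among domains with $C^2$ boundary and requires no convexity,
connectedness, symmetry or analyticity. The center of the sphere is a
vertex of the cone, and the cone consists of a Coxeter system of
hyperplanes and a cylinder over a harmonic cone. An analogous theorem
holds for exponentially decaying sources with edges. The case of
degenerate contact is not settled here.
\end{abstract}

\section{Introduction}

In photoacoustic and thermoacoustic tomography (PAT/TAT) with constant
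sound speed, a detector at the point $x$ records the means of the
source $f$ over the spheres centered at $x$. Frikel and Quinto
\cite{FQ} determined which singularities of $f$ can be seen from a
limited set of detectors, and where artifacts can be added. In their
geometries the object lies on one side of every tangent plane of the
detector surface. For a general surface, waves arrive from both sides
and may cancel. The worst outcome is that a nonzero source produces no
data at all. The set $S(f)$ of detector positions that record nothing
is called the \emph{stationary set} of $f$. Describing these sets is
the basic uniqueness problem for incomplete PAT data \cite{KK}.

Agranovsky and Quinto \cite{AQ96} solved the problem in the plane. In
$\R^n$ they conjectured that every compactly supported $f\ne0$
satisfies
\begin{equation}\label{eq:conj}
 S(f)\subset\bigl(a+h^{-1}(0)\bigr)\cup N,
\end{equation}
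where $a\in\R^n$, $h\ne0$ is a homogeneous harmonic polynomial, and
$N$ is an algebraic set of dimension at most $n-2$. We call this the
\emph{cone conjecture}.

It goes back to Lin and Pinkus that $S(f)$ is algebraic and lies in
the zero set of a harmonic polynomial (see \cite{AQ96}), and the
stationary cones were identified in \cite{AVZ}. The difficulty is to
show that there is a vertex. For $n\geq3$ this was done in \cite{AQ01}
when the support is a finite set or a finite disjoint union of balls.
Ambartsoumian and Kuchment \cite{AK} showed that the hypersurface part
of $S(f)$ is ruled if the outer boundary of the support is connected
and $C^2$, and pointed out that one still has to make the rulings
meet. For a support in $\R^3$ with strictly convex real analytic outer
boundary, Agranovsky \cite{Ag} obtained a union of at most three
cones, whose vertices were not shown to coincide.

We prove the cone conjecture in every dimension under a condition that
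involves only the points where $\supp f$ touches the smallest sphere
enclosing it. Where the support has a $C^2$ boundary, it is enough
that the boundary curve more strongly than the sphere at these points.
Corners are allowed as well. Nothing is assumed about the rest of the
support or about the values of $f$. We find a vertex at the center of
the sphere, and we show that the cone has the same structure as the
one found in \cite{AQ01} for finitely many point sources. We do not
prove the conjecture for all supports; see Section
\ref{sect:conclusions}.

Two ingredients come from \cite{AQ96}: the algebraic description of
$S(f)$, and the theorem on mirror points, which is applied there and
in \cite{Ag} to farthest points of the support. The choice of the
circumcenter imitates the classical proof that a group of isometries
with a bounded orbit has a fixed point. To these we add a microlocal
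argument at the \emph{complex} points of the detector surface, an
inequality for the Taylor coefficients of its defining polynomial
along the lines to the contact points, and a way of averaging these
inequalities.

Section \ref{sect:background} collects the tools we use. Section
\ref{sect:strategy} states the key geometric result, Theorem
\ref{thm:key}, and outlines its proof. The main theorems are in
Section \ref{sect:main}, followed by examples in Section
\ref{sect:examples} and closing comments in Section
\ref{sect:conclusions}. The appendix contains the proofs of the key
result and of the main theorems.

\section{Microlocal Analysis and Harmonic Divisors}\label{sect:background}

Throughout, $n\geq2$. A \emph{source} is a nonzero real distribution
$f=f_1+f_2$ on $\R^n$, where $f_1$ has compact support and
$e^{\eps|x|}f_2\in L^1$ for some $\eps>0$. Its stationary set is
\[
 S(f)=\bigl\{x\in\R^n:\ \ip{f}{\psi(|\cdot-x|^2)}=0
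 \text{ for all }\psi\in C_c^\infty(\R)\bigr\}.
\]
For continuous $f$, this says that all spherical means centered at $x$
are zero.

For $z,w\in\C^n$ we write $z\cdot w=\sum z_jw_j$ and $z^2=z\cdot z$.
A \emph{form} is a homogeneous polynomial. If $F$ is a polynomial,
$[F]_v^{j}(\xi)$ denotes the part of $F(v+\xi)$ of degree $j$ in
$\xi$, and $\ini_vF$ denotes the first nonzero such part. A
\emph{harmonic divisor} is a real polynomial that divides a nonzero
harmonic polynomial.

\begin{lemma}\label{lem:divisor}
Let $P$ be a harmonic divisor. Then its top degree part and every
$\ini_vP$, $v\in\R^n$, are harmonic divisors. Moreover, $P$ has no
repeated factor, each irreducible real factor of $P$ changes sign, and
$P$ divides every polynomial that vanishes at the real zeros of $P$.
\end{lemma}

\begin{proof}
Top degree parts and initial parts are multiplicative, and those of a
harmonic polynomial are harmonic. This gives the first claim. Next we
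recall the argument of Brelot and Choquet. Suppose $Q=gr\neq0$ is
harmonic, with $g\geq0$ nonconstant. Passing to top degree parts, we
may assume that all three are forms. Then $\int gr^2=\int Qr=0$ on
the unit sphere, because $\deg r<\deg Q$. This is impossible, so there
are no repeated factors and no factors of constant sign. Finally, an
irreducible real polynomial that changes sign has a real zero where
its gradient does not vanish, and generates the ideal of its real zero
set \cite[Theorem 4.5.1]{BCR}.
\end{proof}

The first half of the next lemma is known \cite{AQ96,AK}.

\begin{lemma}\label{lem:algebraic}
For every source $f$ there are a harmonic divisor $P$ and an algebraic
set $N$ with $\dim N\leq n-2$ such that
$S(f)=\{x\in\R^n:P(x)=0\}\cup N$. Furthermore,
\begin{equation}\label{eq:gauss}
 \ip{f}{e^{-c(\cdot-z)^2}}=0\qquad
 \text{if }z\in\C^n,\ P(z)=0,\ \operatorname{Re}c>0 .
\end{equation}
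\end{lemma}

\begin{proof}
Let $Q_k(x)=\ip{f}{|x-\cdot|^{2k}}$. Average $f(x+\cdot)$ over all
rotations. The Fourier transform of the average is radial and real
analytic, and its Taylor coefficients are nonzero multiples of the
$Q_k(x)$. Hence $S(f)$ is the set of common real zeros of the
polynomials $Q_k$. They are not all zero, since $f\neq0$. As
$\Delta Q_k=2k(2k+n-2)Q_{k-1}$, the first nonzero one is harmonic.
Let $P$ be their greatest common divisor and $N$ the common real zero
set of the $Q_k/P$.

The left side of \eqref{eq:gauss} is entire in $z$ and vanishes at the
real zeros of $P$. An irreducible real factor of $P$ changes sign, so
it is irreducible over $\C$ and has a regular real zero. The entire
function vanishes on its complex zero set near that point. It
therefore vanishes on all of that set, whose regular part is connected
and dense.
\end{proof}

We call $P$ the \emph{stationary polynomial} of $f$. If $z\in\R^n$ is
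a \emph{regular zero} of $P$, that is, $P(z)=0$ and $\nabla P(z)\ne0$,
then $\sigma_z$ denotes the reflection of $\R^n$ in the tangent
hyperplane to $\{P=0\}$ at $z$.

We write $\WF(f)\subset\WFA(f)$ for the smooth and analytic wavefront
sets, and identify covectors with vectors. Since $f$ is real, both
sets are invariant under $(y,\eta)\mapsto(y,-\eta)$. We need three
known theorems.

\begin{theorem}[{\cite[Theorem 8.5.6]{Ho}}]\label{thm:holmgren}
Let $y\in\supp f$ and $x\neq y$. If $|\cdot-x|$ has a local maximum on
$\supp f$ at $y$, then $(y,x-y)\in\WFA(f)$.
\end{theorem}

\begin{theorem}[{\cite[D\'efinition 6.1, Proposition 6.2]{Sj}}]\label{thm:fbi}
Let $\eta_0\ne0$, and let $\phi(x,p,\eta)$ be real analytic near
$(y,y,\eta_0)$, with $\phi(p,p,\eta)=0$,
$\nabla_x\phi(p,p,\eta)=-\eta$ and
$\operatorname{Im}\phi\geq|x-p|^2/C$. Let $\chi$ be a cutoff function
of small support that equals one near $y$. If
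$\ip{f}{\chi e^{i\lambda\phi(\cdot,p,\eta)}}$ decays exponentially as
$\lambda\to\infty$, uniformly for $(p,\eta)$ near $(y,\eta_0)$, then
$(y,\eta_0)\notin\WFA(f)$.
\end{theorem}

\begin{theorem}[Mirror Points {\cite{AQ96}, \cite[Section 7]{Ag}}]\label{thm:mirror}
Let $f\in C_c(\R^n)$ have zero means over all spheres centered on a
real analytic hypersurface through $z$. If $|\cdot-z|$ has a local
extremum on $\supp f$ at $y$, then the reflection of $y$ in the
tangent hyperplane at $z$ belongs to $\supp f$.
\end{theorem}

On real polynomials we use the Fischer inner product, for which the
monomials are orthogonal and $\|\xi^\beta\|^2=\beta!$. It is invariant
under $O(n)$. If $F,F'$ depend on one group of coordinates and $G,G'$
on the remaining ones, then $\ip{FG}{F'G'}=\ip{F}{F'}\ip{G}{G'}$.

Finally, let $W\subset O(n)$ be a finite reflection group, and let
$\Pi$ be the product of one linear form for each mirror of $W$. Then
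$\Pi\circ g=(\det g)\Pi$ for $g\in W$, and $\Pi$ divides every
polynomial with this transformation law \cite[Section 3.13]{Hu}.

\section{General Strategy}\label{sect:strategy}

Let $K\subset\R^n$ be compact with more than one point. There is a
unique smallest closed ball containing $K$. We denote its center by
$a$ and its radius by $\rho$, and set
\[
 E=\{y\in K:|y-a|=\rho\},\qquad L=\operatorname{span}(E-a).
\]
The points of $E$ are the \emph{contact points}. Among the balls
containing $K$, the smallest is characterized by
\begin{equation}\label{eq:conv}
 a\in\conv E .
\end{equation}

\begin{definition}[Nondegenerate Contact]\label{def:contact}
A point $y\in E$ is \emph{nondegenerate} if there are open
neighborhoods $U$ of $y$ and $O$ of $a$, and a $C^1$ map
$Y:O\to K\cap U$, such that for each $x\in O$ the point $Y(x)$ is the
unique point of $K\cap U$ farthest from $x$. We call $Y$ the
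\emph{branch} at $y$. The set $K$ has \emph{nondegenerate contact} if
every point of $E$ is nondegenerate.
\end{definition}

A nondegenerate point is isolated in $E$, so $E$ is then finite.
Suppose that near $y$ the set $K$ is a $C^2$ hypersurface, or one side
of such a hypersurface, and that all principal curvatures at $y$
exceed $1/\rho$. Then $|\cdot-a|^2$ has a nondegenerate maximum on the
hypersurface at $y$, and the implicit function theorem provides the
branch $Y$.

We study $P$ on the lines through $x$ and $Y(x)$. Theorem
\ref{thm:mirror} restricts its real roots on these lines. The
following lemma restricts the others.

\begin{lemma}\label{lem:complex}
Let $f$ be a source with stationary polynomial $P$, and let
$(y,\eta_0)\in\WFA(f)$. Then $t\mapsto P(y+t\eta_0)$ has no simple
nonreal root.
\end{lemma}

\begin{proof}
Suppose there is one. Since $P$ is real, we may take it in the lower
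half plane. For $(p,\eta)$ near $(y,\eta_0)$ there is then a real
analytic function $t=t(p,\eta)$ with $\operatorname{Im}t<0$ such that
$z=p+t\eta$ is a zero of $P$. Put $c=1/(2it)$, so that
$\operatorname{Re}c>0$. The phase
\[
 \phi(x,p,\eta)=-\eta\cdot(x-p)+ic\,|x-p|^2
\]
satisfies the assumptions of Theorem \ref{thm:fbi}, and
$i\phi=-c(x-z)^2+ct^2|\eta|^2$. By \eqref{eq:gauss},
$\ip{f}{e^{i\lambda\phi}}=0$ for all $\lambda>0$. Inserting the cutoff
$\chi$ causes an exponentially small error. Hence
$(y,\eta_0)\notin\WFA(f)$, a contradiction.
\end{proof}

The rest of the argument involves only a polynomial and a compact set.

\begin{theorem}\label{thm:key}
Let $P$ be a harmonic divisor, and let $K$ have nondegenerate contact.
Assume the following for every branch $Y$ and every $x$ near $a$, with
$V(x)=x-Y(x)$.
\begin{enumerate}
\item[\rm(H1)] The polynomial $s\mapsto P(x+sV(x))$ has no simple
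nonreal root.
\item[\rm(H2)] If $z\in x+\R V(x)$ is a regular zero of $P$, and
$|\cdot-z|$ has a strict local extremum on $K$ at $Y(x)$, then
$\sigma_zY(x)\in K$.
\end{enumerate}
Then $P$ is homogeneous about $a$. More precisely,
\[
 P(a+\xi'+\xi'')=\Pi'(\xi')\,H(\xi''),\qquad \xi'\in L,\ \xi''\in L^\perp,
\]
where $\Pi'$ is a product of real linear forms and $H$ is a form.
Either factor may be constant.
\end{theorem}

Let $d$ be the degree of $P$ and $m$ its order of vanishing at $a$.
We must show that $m=d$. The proof in the appendix proceeds as
follows.

\begin{enumerate}[(a)]
\item Locate all $d$ roots of $P$ on the lines through $x$ and $Y(x)$.
Up to an error $O(|x-a|)$, they lie between $x$ and $Y(x)$.
\item Let $x\to a$. The limiting line may be contained in $\{P=0\}$,
even in its singular locus. We obtain an exact formula for the leading
Taylor term of $P$ along this line.
\item Read off from the formula one inequality at each contact point,
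with $d-m$ on the smaller side.
\item Average these inequalities over the group generated by the
reflections that preserve $E$. The result is a \emph{linear} function
that is at least $d-m$ on $a-E$. Now \eqref{eq:conv} gives $d\leq m$.
\end{enumerate}

\section{Characterization of Stationary Sets in PAT/TAT}\label{sect:main}

A \emph{Coxeter system} is a finite, possibly empty, union of
hyperplanes through a common point that is invariant under the
reflection in each of them.

\subsection{Sources of compact support}

\begin{theorem}[Cone Theorem]\label{thm:main}
Let $f$ be a real distribution of compact support on $\R^n$, and
assume that $K=\supp f$ has nondegenerate contact. Then
\eqref{eq:conj} holds with $a$ the center of the smallest ball
containing $K$. More precisely,
\[
 S(f)=\Sigma\ \cup\ \bigl(a+L+\{\xi''\in L^\perp:H(\xi'')=0\}\bigr)\ \cup\ N,
\]
where $\Sigma$ is a Coxeter system of hyperplanes through $a$ with
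normals in $L$, $H$ is a homogeneous harmonic divisor on $L^\perp$,
possibly constant, and $N$ is algebraic of dimension at most $n-2$.
\end{theorem}

Since $\dim L\geq1$ always, the next statement applies in particular
in the physical dimension $n=3$.

\begin{corollary}\label{cor:planes}
In Theorem \ref{thm:main}, assume also that $\dim L\geq n-2$. Then
$S(f)$ is the union of a Coxeter system through $a$ and an algebraic
set of dimension at most $n-2$. Consequently, $f$ produces nonzero
data on every piece of $C^1$ hypersurface that is not contained in a
finite union of hyperplanes.
\end{corollary}

The hypothesis of Theorem \ref{thm:main} is generic.

\begin{theorem}[Generic Supports]\label{thm:generic}
Among the closures of bounded open sets with $C^2$ boundary, those
with nondegenerate contact form an open and dense set in the $C^2$
topology.
\end{theorem}

\begin{remark}
The detector piece in Corollary \ref{cor:planes} may be arbitrarily
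small, and the source may lie on both sides of it. As usual in
uniqueness questions, $f$ is the difference of two objects with the
same data. The hypothesis thus concerns the set on which the two
objects differ.
\end{remark}

\subsection{Sources with edges}

The singular support can take the place of the support. Compact
support is then unnecessary.

\begin{theorem}[Cone Theorem for Edges]\label{thm:edges}
Let $f$ be a source such that $K=\singsupp f$ is compact and has
nondegenerate contact. Assume that $(Y(x),x-Y(x))\in\WF(f)$ for every
branch $Y$ and every $x$ near $a$. Then the conclusions of Theorem
\ref{thm:main} and Corollary \ref{cor:planes} hold, with $a$ and $L$
determined by this set $K$.
\end{theorem}

\begin{remark}
Let $f=g\chi_D+g_0$, where $D$ is a bounded open set with smooth
boundary, $g$ is smooth and nonzero on a dense subset of $\partial D$,
and $g_0$ is smooth and decays exponentially. Then $\WF(f)$ is the
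conormal bundle of $\partial D$. So Theorem \ref{thm:edges} applies
whenever $\overline D$ has nondegenerate contact, whatever the
background $g_0$ may be.
\end{remark}

\section{Examples}\label{sect:examples}

\begin{example}
Suppose the convex hull of $\supp f$ is an ellipsoid with a unique
longest axis. The contact points are the ends of that axis, and they
are nondegenerate. Up to codimension two, $S(f)$ consists of a
cylinder along this axis over a harmonic cone, and the central
hyperplane perpendicular to the axis. Either part may be absent.
\end{example}

\begin{example}
If the support is a finite set with at least two points, every branch
is constant. If it is a union of finitely many balls, none of which
contains all the others, the curvature condition holds. Thus Theorem
\ref{thm:main} recovers the conical structure obtained in \cite{AQ01}
for these supports. The balls need not be disjoint.
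\end{example}

\begin{example}\label{ex:sharp}
Both parts of the cone can occur together. Let $L\neq\{0\}$ be a
subspace, $W$ a finite reflection group on $L$ with mirror polynomial
$\Pi$, and $H\neq0$ a harmonic form on $L^\perp$. Choose a finite
$W$-invariant set $X=-X$ of unit vectors spanning $L$, and put
\[
 f(x)=\Pi(x')H(x'')\sum_{p\in X}\chi_{B(p,\eps)}(x).
\]
The support has nondegenerate contact. The function $f$ is odd across
every mirror of $W$, and by the Funk--Hecke formula in $x''$ its means
also vanish about every zero of $H$. So $\{\Pi H=0\}\subset S(f)$.
\end{example}

\begin{example}
Some condition at infinity is needed. Let $\ell_1,\ell_2$ be skew
lines in $\R^3$, and let
$f=\psi(\operatorname{dist}(\cdot,\ell_1))
-\psi(\operatorname{dist}(\cdot,\ell_2))$ with
$0\neq\psi\in C_c^\infty(0,\infty)$. All means of $f$ vanish about the
points equidistant from the two lines. These form a hyperbolic
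paraboloid.
\end{example}

\section{Concluding Remarks}\label{sect:conclusions}

We have proved the cone conjecture in all dimensions for supports with
nondegenerate contact, located a vertex, and described the cone. Any
counterexample must touch its circumscribed sphere degenerately.

The general conjecture is not proved here. Degenerate contact does
occur: if $h$ is a harmonic form and $g$ has compact support, then
$f=h(x)g(|x|)$ has the whole sphere as its contact set. Its stationary
set contains $h^{-1}(0)$, which in general is neither a union of
hyperplanes nor a cylinder. So the detailed description in Theorem
\ref{thm:main} needs a hypothesis, although \eqref{eq:conj} may not.
Our proof uses nondegeneracy twice. It makes the family of lines near
a contact point linear to first order, and it turns the mirror
condition into a finite group over which one can average.

\appendix
\section{Proofs of Theorems \ref{thm:key}, \ref{thm:main},
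\ref{thm:generic}, and \ref{thm:edges}}

\begin{proof}[Proof of Theorem \ref{thm:key}]
We may assume that $a=0$, $\rho=1$ and $d=\deg P\geq1$. Write
$P=P_m+\dots+P_d$ as a sum of forms, with $P_m\neq0$, and set $P_l=0$
for other $l$. Let $E=\{y_1,\dots,y_r\}$, with branches $Y_l$ and
disjoint neighborhoods $U_l$. All branches are defined on one ball $O$
about $0$, which we shrink when necessary. Let $\mathcal R$ be the set
of vectors $\alpha=y_i-y_j$, $i\neq j$, for which the reflection in
$\alpha^\perp$ maps $E$ onto itself.

\medskip\noindent\emph{Step 1: geometry of a branch.}
Fix a contact point $y_i$, and write $Y=Y_i$, $V(x)=x-Y(x)$ and
$v=V(0)=-y_i$. Put $\varphi_l(x)=\frac12|x-Y_l(x)|^2$. The function
$\varphi_i(x)-\frac12|x|^2$ is a maximum of affine functions of $x$.
It is therefore convex, and its gradient is $-Y(x)$. Hence
$\varphi_i$ is $C^2$, $\nabla\varphi_i=V$, and
\[
 A(x):=DV(x)\quad\text{is symmetric, with}\quad A(x)\geq I .
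\]
For $z=x+sV(x)$, $y=Y(x)$ and any $y'\in\R^n$, we have the identity
\begin{equation}\label{eq:dist}
 |z-y'|^2-|z-y|^2=(1+s)\bigl(|x-y'|^2-|x-y|^2\bigr)-s|y'-y|^2 .
\end{equation}
The difference $|x-y'|^2-|x-y|^2$ is at most $0$ for $y'\in K\cap U_i$,
and at most $4|x|$ for every $y'\in K$. So it is at most
$C_0|x|\,|y'-y|^2$ on $K$, for some constant $C_0$. We may assume that
$C_0|x|\leq\frac12$ on $O$. Then \eqref{eq:dist} shows that
\begin{equation}\label{eq:unique}
\begin{aligned}
 &Y(x)\text{ is the unique point of $K$ farthest from $z$, if }s>2C_0|x|,\\
 &Y(x)\text{ is the unique point of $K$ nearest to $z$, if }s<-1 .
\end{aligned}
\end{equation}
We also have
\begin{equation}\label{eq:ray}
 Y(x+sV(x))=Y(x)\qquad\text{for small }|x|\text{ and }|s| .
\end{equation}
For $s\geq0$ this follows from \eqref{eq:dist}. For $s<0$, put
$s'=-s/(1+s)>0$ and solve $x=z+s'V(z)$ for $z$ near $0$ by the
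contraction principle. Then $Y(x)=Y(z)$ and $V(x)=(1+s')V(z)$, so
$z=x+sV(x)$. In particular $V(sv)=(1+s)v$. Thus $A:=A(0)$ satisfies
$Av=v$.

\medskip\noindent\emph{Step 2: regular zeros near the center.}
Let $z$ be a regular zero of $P$ close to $0$. By (H2) with $x=z$, each
point $\sigma_zY_l(z)$ lies in $K$. Its norm is at least $1-2|z|$, so
its distance from $E$ tends to $0$ as $z\to0$. Let $y_{\pi(l)}$ be the
contact point near it. Since $\sigma_z$ is an isometric involution,
$\pi$ is an involution of $\{1,\dots,r\}$. Since $\sigma_z$ preserves
distances from $z$, we have $\varphi_{\pi(l)}(z)\geq\varphi_l(z)$ for
all $l$. Equality follows, and uniqueness of the farthest points gives
\begin{equation}\label{eq:pairing}
 \sigma_zY_l(z)=Y_{\pi(l)}(z),\qquad\varphi_{\pi(l)}(z)=\varphi_l(z).
\end{equation}
There are only finitely many involutions. After shrinking $O$, we may
therefore assume that each one that occurs does so at regular zeros
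arbitrarily close to $0$. Suppose $j=\pi(i)\neq i$, and let $z\to0$
through such zeros. Then $\sigma_z$ is the reflection exchanging
$Y_i(z)$ and $Y_j(z)$, and it tends to the reflection in
$(y_i-y_j)^\perp$. By \eqref{eq:pairing} the limit preserves $E$.
Hence $y_i-y_j\in\mathcal R$.

\medskip\noindent\emph{Step 3: location of the roots.}
Let $O^*=\{x\in O:P_d(V(x))\neq0\}$. This set is open and dense in
$O$, because $V$ is a local diffeomorphism. For $x\in O^*$, write
\begin{equation}\label{eq:factor}
 P(x+sV(x))=P_d(V(x))\prod_{j=1}^d\bigl(s-s_j(x)\bigr).
\end{equation}
We claim that there are $\delta,C>0$ such that, for small $x\in O^*$,
every root $s=s_j(x)$ is real and satisfies
\begin{equation}\label{eq:roots}
 -1\leq s\leq-\delta\qquad\text{or}\qquad
 \Bigl|s+\frac{\alpha\cdot x}{\alpha\cdot v}\Bigr|\leq C|x|^2
 \ \text{ for some $\alpha\in\mathcal R$ with $\alpha\cdot v\neq0$.}
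\end{equation}
Choose $\delta$ so small that the eigenvalues of $A(x)$ are at most
$1/\delta$, and that \eqref{eq:ray} and Step 2 apply to $x+sV(x)$ for
real $|s|\leq\delta$ and small $x$. Then $I+sA(x)$ is invertible for
all $s\in\C\setminus[-1,-\delta]$.

By continuity of the roots, it suffices to prove the claim on the open
dense subset of $O^*$ where the number of distinct roots is locally
constant. There the multiplicities are locally constant. Each root is
locally a $C^1$ function $s(x)$, since it is a simple root of a
suitable $s$-derivative of \eqref{eq:factor}. Consider a root
$s(x)\notin[-1,-\delta]$, and put $z(x)=x+s(x)V(x)\in\C^n$. Its
Jacobian matrix is
\[
 Dz=(I+sA(x))+V(x)\,ds ,
\]
which has rank at least $n-1$ over $\C$.

We first show that the root is simple. If not, then
$\nabla P(z)\cdot V=0$ on an open set of $x$. Differentiating
$P(z(x))=0$ gives $(I+sA(x))\nabla P(z)=0$, so $\nabla P(z)=0$. Thus
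$z$ maps this open set into the singular locus of the complex
hypersurface $\{P=0\}$. That locus has dimension at most $n-2$, since
$P$ has no repeated factor. Filtering it by its iterated singular
loci, we find a smaller open set that $z$ maps into a complex manifold
of dimension at most $n-2$. The columns of $Dz$ are tangent to this
manifold, which contradicts the bound on the rank.

By (H1) the root is real. So $z$ is a regular zero of $P$, and $V(x)$
is transversal to the tangent hyperplane at $z$. As $s\neq-1$, we get
$\sigma_zY(x)\neq Y(x)$. These two points are equally far from $z$,
so (H2) and \eqref{eq:unique} exclude $s<-1$ and $s>2C_0|x|$.

There remains the case $-\delta<s\leq2C_0|x|$. Now $Y(z)=Y(x)$ by
\eqref{eq:ray}, so in Step 2 we have $j=\pi(i)\neq i$. Put
$\alpha=y_i-y_j\in\mathcal R$, and note that
$\alpha\cdot v=y_i\cdot y_j-1\neq0$. Since
$\varphi_l(z)=\frac12-y_l\cdot z+O(|z|^2)$, equation
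\eqref{eq:pairing} gives $\alpha\cdot z=O(|z|^2)$. That is,
\[
 \alpha\cdot x+s\,\alpha\cdot v=O(|x|^2+s^2),
\]
with a constant independent of $\delta$. For small $\delta$ this
implies $s=O(|x|)$, and then the second alternative in
\eqref{eq:roots}.

\medskip\noindent\emph{Step 4: the Taylor expansion along $\R v$.}
Let $\mu\geq0$ be the order of vanishing of $P_d$ at $v$, and put
$G(\xi)=(\ini_vP_d)(A\xi)$. Since $P_d$ is homogeneous, $\ini_vP_d$ is
invariant under translation along $v$. The same holds for $G$,
because $Av=v$. We have
\begin{equation}\label{eq:lead}
 P_d(V(\eps\xi))=\eps^\mu\bigl(G(\xi)+o(1)\bigr),\qquad\eps\to0^+ .
\end{equation}
For fixed $s>0$, the map $x\mapsto x+sV(x)$ is a local diffeomorphism
taking $0$ to $sv$. By \eqref{eq:factor} and \eqref{eq:roots},
$P(x+sV(x))=O(|x|^\mu)$. So $P$ vanishes to order at least $\mu$ at
$sv$ for every $s>0$. Separating powers of $s$, we see that each $P_l$
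vanishes to order at least $\mu$ at $v$, and that
\[
 T_s:=[P]^\mu_{sv}=\sum_{l\geq\mu}s^{l-\mu}\,[P_l]^\mu_v
\]
is a polynomial in $s$.

Let $G(\xi)\neq0$. Put $x=\eps\xi$ in \eqref{eq:factor}, divide by
$\eps^\mu$, and let $\eps\to0^+$. We obtain
\[
 T_s\bigl((I+sA)\xi\bigr)=G(\xi)\,p_\xi(s),\qquad
 p_\xi(s)=\lim_{\eps\to0^+}\prod_{j=1}^d\bigl(s-s_j(\eps\xi)\bigr).
\]
The roots of $p_\xi$ lie in $[-1,-\delta]\cup\{0\}$. Hence the
coefficient of each power of $s$ on the left is a form of degree $\mu$
in $\xi$ that is bounded by a constant times $|G(\xi)|$. Apply Lemma
\ref{lem:divisor} to the harmonic divisor $\ini_vP_d$. It shows that
each of these forms is a constant multiple of $G$. So $p_\xi$ does not
depend on $\xi$. Write it as $c\,s^k\prod_{j=1}^{d-k}(1+\tau_js)$,
with $c>0$ and $\tau_j\geq1$. Then, for $s\geq0$,
\begin{equation}\label{eq:T}
 T_s(\xi)=c\,s^k\prod_{j=1}^{d-k}(1+\tau_js)\;G\bigl((I+sA)^{-1}\xi\bigr).
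\end{equation}

Next set $s=0$ and $x=\eps\xi$ in \eqref{eq:factor}. Exactly $k$ roots
tend to zero, and they obey the second alternative in
\eqref{eq:roots}. By \eqref{eq:lead}, along some sequence
$\eps\to0^+$,
\[
 \eps^{-\mu-k}P(\eps\xi)\longrightarrow
 c\,G(\xi)\prod_{j=1}^k\frac{\alpha_j\cdot\xi}{\alpha_j\cdot v},
 \qquad\alpha_j\in\mathcal R .
\]
This holds for every $\xi$ with $G(\xi)\neq0$. So $P_l=0$ for
$l<\mu+k$, and the limit equals $P_{\mu+k}(\xi)$. The $\alpha_j$ may
depend on $\xi$, but there are finitely many choices, and one of them
must give an identity of polynomials. Therefore
\begin{equation}\label{eq:Pm}
 m=\mu+k,\qquad
 P_m(\xi)=c\,G(\xi)\prod_{j=1}^k\frac{\alpha_j\cdot\xi}{\alpha_j\cdot v}.
\end{equation}
Let $\mathcal D=(A\xi)\cdot\nabla_\xi$ and $\gamma=\sum_j\tau_j$.
Comparing the coefficients of $s^k$ and $s^{k+1}$ in \eqref{eq:T}, we
find
\begin{equation}\label{eq:jets}
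 \ini_vP_m=cG,\qquad[P_{m+1}]^\mu_v=c\,(\gamma G-\mathcal DG).
\end{equation}

\medskip\noindent\emph{Step 5: an inequality at each contact point.}
Take orthonormal coordinates in which $A$ is diagonal, with entries
$a_1,\dots,a_n\geq1$. The monomial $\xi^\beta$ is an eigenvector of
$\mathcal D$ with eigenvalue $\sum_l\beta_la_l$. For a polynomial
$F\neq0$, let $\wt F$ be the largest of these numbers among the
monomials of $F$. Then
\begin{equation}\label{eq:wt}
 \wt(FF')=\wt F+\wt F',\qquad
 \ip{\mathcal DF}{F}\leq(\wt F)\,\|F\|^2 .
\end{equation}
Let $\xi^\beta$ be a monomial of $G$. By \eqref{eq:T}, its coefficient
in $T_s$ is a nonzero multiple of
\[
 s^k\prod_j(1+\tau_js)\Big/\prod_l(1+a_ls)^{\beta_l}.
\]
This is a polynomial in $s$. Hence the numbers $a_l$, each repeated
$\beta_l$ times, account for $\mu$ of the $\tau_j$. There are
$d-k-\mu=d-m$ other $\tau_j$, and each is at least $1$. Consequently,
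\begin{equation}\label{eq:gain}
 \gamma-\wt G\ \geq\ d-m .
\end{equation}

\medskip\noindent\emph{Step 6: the tangent cone at the center.}
Let $W$ be the group generated by the reflections in $\alpha^\perp$,
$\alpha\in\mathcal R$. It permutes $E$ and fixes $L^\perp$ pointwise,
so it is finite and its mirrors have normals in $L$. Let $\Pi$ be its
mirror polynomial, with $\Pi=1$ if $W$ is trivial. By Lemma
\ref{lem:divisor}, $P_m$ has no repeated factor. So we can write
\[
 P_m=\Pi'H,
\]
where $\Pi'$ divides $\Pi$ and $H$ is prime to $\Pi$. For each
$v\in-E$, equation \eqref{eq:Pm} shows that $H$ divides the
corresponding form $G$, which is invariant under translation along
$v$. Thus $H$ is invariant along every $v\in-E$. It depends only on
$\xi''$, where $\xi=\xi'+\xi''\in L\oplus L^\perp$. It remains to
prove that $m=d$.

\medskip\noindent\emph{Step 7: averaging.}
Put $w=\Pi/\Pi'$, $F_0=wP_m=\Pi H$ and $F_1=wP_{m+1}$. For $v\in-E$,
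let $\Pi_v$ and $\Pi'_v$ be the products of those linear factors of
$\Pi$ and $\Pi'$ that vanish at $v$. Then
\[
 B_v:=\ini_vF_0=c_v\,\Pi_v(\xi')H(\xi''),\qquad c_v\neq0,
\]
and the form $G$ belonging to $v$ is a constant multiple of
$\Pi'_vH$. Define a linear functional on polynomials by
\[
 \Lambda_v(F)=\frac{\ip{[F]_v^{\deg B_v}}{B_v}}{\|B_v\|^2}.
\]
We first prove that
\begin{equation}\label{eq:lower}
 \Lambda_v(F_1)\geq d-m\qquad\text{for all }v\in-E .
\end{equation}
Since $P_{m+1}$ vanishes to order at least $\mu$ at $v$, equation
\eqref{eq:jets} gives
\[
 [F_1]_v^{\deg B_v}=B_v\Bigl(\gamma-\frac{\mathcal DG}{G}\Bigr)
 =B_v\Bigl(\gamma-\sum_{\ell}\frac{\mathcal D\ell}{\ell}
   -\frac{\mathcal DH}{H}\Bigr),
\]
where $\ell$ runs over the linear factors of $\Pi'_v$. For such a
factor, write $\mathcal D\ell=\kappa_\ell\,\ell+\ell'$, with
$\kappa_\ell=\ip{\mathcal D\ell}{\ell}/\|\ell\|^2$ and
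$\ell'\perp\ell$. The reflection in $\{\ell=0\}$ belongs to $W$ and
fixes $v$. Under it, $B_v$ is odd and $B_v\ell'/\ell$ is even, so they
are orthogonal. For the last term, $\mathcal DH$ is the sum of a form
in $\xi''$ alone and a form of lower degree in $\xi''$. Only the first
contributes to the inner product with $B_v$, and that inner product
factors. Therefore, by \eqref{eq:wt},
\[
 \Lambda_v(F_1)=\gamma-\sum_\ell\kappa_\ell-\frac{\ip{\mathcal DH}{H}}{\|H\|^2}
 \ \geq\ \gamma-\sum_\ell\wt\ell-\wt H=\gamma-\wt G .
\]
Now \eqref{eq:gain} gives \eqref{eq:lower}.

For $g\in W$ we have $F_0\circ g=(\det g)F_0$, and hence
$\Lambda_{gv}(F)=(\det g)\Lambda_v(F\circ g)$. The polynomial
$|W|^{-1}\sum_g(\det g)\,F_1\circ g$ has the same transformation law
as $\Pi$. It therefore equals $\Pi J$, where $J$ is a form of degree
$\deg H+1$, possibly zero. Since $W$ permutes $-E$, \eqref{eq:lower}
yields
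\begin{equation}\label{eq:average}
 \Lambda_v(\Pi J)=\frac1{|W|}\sum_{g\in W}\Lambda_{gv}(F_1)\geq d-m,
 \qquad v\in-E .
\end{equation}
Only the part of $J$ of degree $\deg H$ in $\xi''$ contributes to the
left side. This part is linear in $\xi'$, say
$\sum_l\xi'_lJ_l(\xi'')$. As
$\Pi(v+\xi')=c_v\Pi_v(\xi')+\text{terms of higher degree}$, we get
\[
 \Lambda_v(\Pi J)=\sum_lv_l\,\frac{\ip{J_l}{H}}{\|H\|^2}.
\]
This is a linear function of $v\in L$. By \eqref{eq:conv}, the origin
is a convex combination of the points of $-E$. So \eqref{eq:average}
gives $0\geq d-m$, and $P=P_m=\Pi'H$.
\end{proof}

\bigskip
\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:planes}]
Let $P$ be the stationary polynomial of $f$. By Theorem
\ref{thm:holmgren}, $(Y(x),V(x))\in\WFA(f)$, so Lemma
\ref{lem:complex} gives (H1).

To check (H2), let $f_\eps$ be the convolution of $f$ with a smooth
radial mollifier supported in a ball of radius $\eps$. Then
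$S(f)\subset S(f_\eps)$, and $\supp f_\eps\to K$ in the Hausdorff
metric. A point $y$ of strict local extremum of $|\cdot-z|$ on $K$ is
therefore a limit of points $y_\eps$ of local extremum on
$\supp f_\eps$. Theorem \ref{thm:mirror} gives
$\sigma_zy_\eps\in\supp f_\eps$, and so $\sigma_zy\in K$.

By Theorem \ref{thm:key}, $P(a+\xi)=\Pi'(\xi')H(\xi'')$. This form
divides a nonzero harmonic polynomial, hence its top degree part $h$.
Together with Lemma \ref{lem:algebraic}, this proves \eqref{eq:conj}.
Expand $h$ in monomials of $\xi'$. A nonzero coefficient of a monomial
of highest degree is harmonic in $\xi''$ and divisible by $H$. So $H$
is a harmonic divisor on $L^\perp$.

The set $\Sigma=a+\{\Pi'=0\}$ is the union of all hyperplanes in
$S(f)$ with normal in $L$. By the classical reflection principle (see
\cite[Section 7]{Ag}), $f$ is odd across every hyperplane contained in
$S(f)$. The reflection in such a hyperplane therefore preserves $S(f)$
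and $K$, and its linear part preserves $L$. Hence $\Sigma$ is a
Coxeter system.

If $\dim L^\perp\leq2$, every nonconstant real harmonic form on
$L^\perp$ is a product of real linear forms. Then $\{P=0\}$ is a union
of hyperplanes through $a$, and it is a Coxeter system for the same
reason. If a $C^1$ hypersurface lies in $S(f)$, its points outside $N$
are dense in it, so it lies in $\{P=0\}$. This proves the corollary.
\end{proof}

\bigskip
\begin{proof}[Proof of Theorem \ref{thm:generic}]
For a $C^2$ boundary, nondegeneracy of $y\in E$ is equivalent to the
condition that all principal curvatures at $y$ exceed $1/\rho$.
Sufficiency was noted after Definition \ref{def:contact}. For
necessity, differentiate at $x=a$ the equation which says that $Y(x)$
is a critical point of $|\cdot-x|^2$ on $\partial K$. It shows that
the Hessian of $|\cdot-a|^2$ on $\partial K$ at $y$ is surjective,
hence negative definite.

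The center $a$ and the radius $\rho$ depend continuously on $K$, and
the contact points of a nearby domain are close to $E$. So the
curvature condition is open.

For density, use \eqref{eq:conv} to choose a finite set $E_0\subset E$
with $a\in\conv E_0$, and put
\[
 g(x)=\prod_{y\in E_0}|x-y|^2,\qquad
 \Phi_\eps(x)=a+(1-\eps g(x))(x-a).
\]
For small $\eps>0$, the map $\Phi_\eps$ is a diffeomorphism near $K$
that is $C^2$ close to the identity. The set $\Phi_\eps(K)$ lies in
the same ball as $K$ and meets the sphere exactly in $E_0$. By
\eqref{eq:conv}, this is still the smallest ball. At each $y\in E_0$
the function $g$ has a nondegenerate minimum with value $0$. Hence
$|\Phi_\eps-a|^2=(1-\eps g)^2|\cdot-a|^2$ has a nondegenerate maximum
on $\partial K$ at $y$.
\end{proof}

\bigskip
\begin{proof}[Proof of Theorem \ref{thm:edges}]
Since $\WF(f)\subset\WFA(f)$, Lemma \ref{lem:complex} gives (H1).

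For (H2), let $z$ be a regular zero of $P$ on the line through $x$ and
$y=Y(x)$. We may assume that $\sigma_zy\neq y$. Then
$(y,y-z)\in\WF(f)$. The spherical mean transform with centers on
$\{P=0\}$ near $z$ is an elliptic Fourier integral operator. Its
canonical relation (see \cite[proof of Lemma 4.3]{AQ96} and the
appendix of \cite{FQ}) relates $(z+t\omega,\tau\omega)$, where
$|\omega|=1$ and $\tau\neq0$, to the covector
$\tau(\omega^{\rm tan},1)$ above the sphere with center $z$ and radius
$t$. Here $\omega^{\rm tan}$ is the component of $\omega$ tangent to
the hypersurface. The relation is locally a canonical graph where
$\omega$ is not tangent.

The covector $\theta$ related to $(y,y-z)$ has exactly one other
preimage, which lies above $\sigma_zy$. Suppose that
$\sigma_zy\notin K$. Split $f$ by a pseudodifferential cutoff to a
small conic neighborhood of $(y,y-z)$. By ellipticity, the transform
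of the localized part is singular at $\theta$. The remainder is
microlocally smooth at both preimages, so its transform is smooth at
$\theta$. The two transforms add up to zero, a contradiction. Thus
(H2) holds.

Theorem \ref{thm:key} now applies, and the proof ends like that of
Theorem \ref{thm:main}. The reflection principle remains valid for a
source $f$. Indeed, if a hyperplane lies in $S(f)$, then the solution
$e^{t\Delta}f$ of the heat equation vanishes on it for $t>0$. Its even
part has zero Cauchy data there, so that part vanishes by Holmgren's
theorem and analyticity in $x$.
\end{proof}

\end{document}
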